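\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=26mm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\sB}{\mathscr B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Far-field Layer and Saffman's Lift Force\\
for Steady Viscous Shear Flow past a Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the stationary Navier--Stokes equations outside a
three-dimensional body placed in an unbounded simple shear flow.
We construct solutions for all small shear and slip Reynolds numbers,
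with estimates uniform in both. As the shear Reynolds number $\gamma$
tends to zero, a far-field layer forms at distance $\gamma^{-1/2}$ from
the body. We give its profile explicitly and show that, together with the
Stokes flow, it approximates the solution in the whole fluid domain.
The value of the profile at the origin determines the first inertial
correction to the force. For a sphere this proves the lift formula that
Saffman derived formally in 1965, with an error bound, throughout his
parameter regime. We also obtain exact solutions of the fluid--rigid body
system in which a sphere crosses the streamlines at a constant speed.
\end{abstract}

\begin{description}
\item[{\it Keywords:}] stationary Navier--Stokes equations, exterior domain,
Couette flow, far-field layer, Saffman lift, lateral migration
\item[{\it 2020 Mathematics Subject Classification:}] 35Q30, 76D05, 76M45, 35B25.
\end{description}

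\section{Introduction}

This paper concerns a viscous incompressible fluid flowing steadily past a
body in an unbounded shear flow. At small Reynolds number the flow near the
body is close to a Stokes flow. Convection still balances diffusion in a
region that recedes to infinity as the Reynolds number decreases. This
region is a {\it far-field layer}, and it is responsible for the lift on a
small sphere.

Let $\sB$ be a bounded smooth domain in the unit ball of $\R^3$ such that
$\Omega:=\R^3\setminus\overline\sB$ is connected. With the density and the
viscosity normalized to one, the velocity $v$ and the pressure $\pi$ satisfy
\begin{equation}\label{ns}
\left\{
\begin{aligned}
&-\Delta v+v\cdot\nabla v+\nabla\pi=0,\quad \dv v=0 &&\text{in }\Omega,\\
&v=h &&\text{on }\partial\sB,\\
&v(x)-U(x)\to0 &&\text{as }|x|\to\infty,
\end{aligned}\right.
\qquad U(x):=V+\gamma x_2e_1 .
\end{equation}
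Here $\gamma>0$ is the shear Reynolds number, and $V\in\R^3$ is the slip
velocity, whose length is the slip Reynolds number. The field $h$ is smooth
and tangential. The main examples are $h=0$ and, for a rotating sphere,
$h=\omega\times x$. The force and the torque on the body are
\[
F:=\int_{\partial\sB}\mathbb T(v,\pi)n\,dS,\qquad
L:=\int_{\partial\sB}x\times\mathbb T(v,\pi)n\,dS,
\]
where $\mathbb T(v,\pi)=\nabla v+{}^t\nabla v-\pi I$ and $n$ points out of $\sB$.

In the Stokes approximation a sphere with $V=V_1e_1$ feels no lateral force;
see Bretherton \cite{Br}. Particles nevertheless do migrate across
streamlines, as in the experiments of Segr\'e and Silberberg \cite{SS}.
Saffman \cite{Sa} found by matched asymptotic expansions that the unit
sphere should experience the lift
\begin{equation}\label{saff}
F_2\sim c_S\,\gamma^{1/2}V_1,\qquad c_S\approx6.46,\qquad
\text{when }\ |V|+|\omega|\ll\gamma^{1/2}\ll1 .
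\end{equation}
Harper and Chang \cite{HC} extended the calculation to general bodies.
McLaughlin \cite{Mc} treated $|V|\sim\gamma^{1/2}$, and Miyazaki, Bedeaux and
Bonet Avalos \cite{MBA} computed the full friction tensor. All of these
derivations are formal. They assume that \eqref{ns} has a solution and that
the nonlinear term is negligible at infinity.

For a uniform stream, $\gamma=0$, the theory is classical. Solutions were
constructed by Leray \cite{Le} and Finn \cite{Fi}; see Galdi \cite{Ga}. The
low Reynolds number expansion, in the tradition of Proudman and Pearson
\cite{PP}, was studied rigorously by Fischer, Hsiao and Wendland \cite{FHW}.
These methods do not cover $\gamma>0$, however small. The energy identity for
$u=v-U$ contains the term $\gamma\int u_1u_2$, which the Dirichlet integral
does not control in $\Omega$, and the drift $\gamma x_2\partial_1$ is
unbounded. For the evolution problem, linearly growing velocities were treated
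locally in time by Hieber and Sawada \cite{HS}, and the stability of Couette
flow in $\mathbb T\times\R\times\mathbb T$ was studied by Bedrossian, Germain
and Masmoudi \cite{BGM}. We know of no earlier existence theorem for the
three-dimensional problem \eqref{ns} with $\gamma>0$, and of no proof of
\eqref{saff}. We supply both.

Our uniform approximation \eqref{comp} is modeled on that of Matsumura and Suzuki \cite{MS} for the
vanishing heat conductivity limit of radial gas flows. They keep a linear
coupling term inside the principal operator in order to obtain estimates
uniform in the small parameter. They then subtract from the solution both the
limiting solution and an explicit layer that lives on a diverging spatial
scale. In our problem an analogous coupling is the lift-up term $\gamma u_2e_1$, and
the scale is $\gamma^{-1/2}$. The layer is the one that Saffman found formally.

Several tools are borrowed as well. The linear problem is solved by Kelvin's
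shearing waves \cite{Ke}. The body is replaced by an unknown surface force, as
in \cite{MBA}. Pointwise bounds on Fourier transforms serve as norms, as in
Cannone and Karch \cite{CK}. The main new ingredient is a pair of anisotropic
Fourier majorants, one for the velocity and a smaller one for its
cross-stream component. They survive both the shear and the nonlinearity,
uniformly in $\gamma$ and $V$.

We end this section with notation. We write $\hat u(k)=\int e^{-ik\cdot x}u\,dx$,
$P(k)=I-k\otimes k/|k|^2$, $\kappa=|(k_1,k_3)|$ and $k_\perp=(k_2,k_3)$.
The parts of $u$ with frequencies $|k|\le1$ and $|k|>1$ are $u^\flat$ and
$u^\sharp$. The ball of radius $r$ about $x$ is $\mathbb B_r(x)$, and
$\mathbb B_r:=\mathbb B_r(0)$. We set
$\|u\|_\ul:=\sup_x\|u\|_{H^1(\mathbb B_1(x))}$, intersecting the balls with
$\Omega$ if $u$ is defined only there. The space $C_0$ consists of the
continuous functions that vanish at infinity. The constants $c$, $C$ and those
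implicit in $\lesssim$ and $O(\cdot)$ are independent of $\gamma$, $V$ and $h$.

\section{Main Results}\label{S2}

Throughout the paper we set
\[
\ve:=\gamma^{1/2},\qquad \delta:=\gamma+|V|+\|h\|_{H^{1/2}(\partial\sB)} .
\]
Our first result is solvability. It imposes no relation between $V$ and $\gamma$.

\begin{thm}\label{thm1}
There exist $\delta_0\in(0,1)$ and $C$, depending only on $\sB$, such that if
$\gamma>0$ and $\delta\le\delta_0$, then \eqref{ns} has a solution $(v,\pi)$
that is smooth in $\overline\Omega$ and satisfies
$\|v-U\|_\ul\le C\delta$ and $\pi+\gamma V_2x_1\in C_0+L^2$.
The convergence $v-U\to0$ at infinity is uniform.
\end{thm}

All the statements below refer to the solution constructed in the proof of
this theorem.

The limiting problem is the exterior Stokes problem. Let $u^0$ be the Stokes
flow that equals $h-U$ on $\partial\sB$ and vanishes at infinity, and let $F_0$
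be the force it exerts. The resistance matrix $R$ is defined by requiring that
the constant boundary value $-V$ produce the force $RV$. For the unit sphere
with $h=\omega\times x$, the laws of Stokes and Fax\'en give
\begin{equation}\label{faxen}
R=6\pi I,\qquad F_0=6\pi V,\qquad L_0=-8\pi\left(\omega+\tfrac\gamma2e_3\right),
\end{equation}
where $L_0$ is the torque of $u^0$.

We next describe the layer. For $t\ge0$ and $k\in\R^3$ with $\kappa\ne0$, put
\[
K=K(t):=k+\gamma tk_1e_2,\qquad
E:=\int_0^t|K(s)|^2ds=t|k|^2+\gamma t^2k_1k_2+\tfrac13\gamma^2t^3k_1^2 .
\]
Define the real matrix $G(t,k)$ by $G\xi:=e^{-E}a$, where $a$ is determined by
\begin{equation}\label{Gdef}
\begin{gathered}
k\cdot a=0,\qquad |k|^2a_2=m:=\kappa^2\xi_2-K_2(t)(k_1\xi_1+k_3\xi_3),\\
k_3a_1-k_1a_3=k_3\xi_1-k_1\xi_3-\gamma k_3m\int_0^t\frac{ds}{|K(s)|^2}.
\end{gathered}
\end{equation}
Let $G_0(t,k):=e^{-t|k|^2}P(k)$ be the corresponding matrix without shear.
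The profile of the layer is
\begin{equation}\label{Hdef}
H(y):=\frac1{(2\pi)^3}\int_{\R^3}\int_0^\infty(G-G_0)\big|_{\gamma=1}\,
e^{ik\cdot y}\,dt\,dk,\qquad M:=H(0).
\end{equation}

\begin{pro}\label{pro2}
The integral \eqref{Hdef} converges absolutely and $H\in C_0$. Moreover,
\begin{equation}\label{cS}
c_S:=-36\pi^2M_{21}
=\frac9{2\pi}\int_0^\infty\left(\int_{\R^3}\frac{k_1(k_2+tk_1)}{|k|^2}\,
e^{-t|k|^2-t^2k_1k_2-t^3k_1^2/3}\,dk\right)dt>0 .
\end{equation}
\end{pro}

The far-field layer is
\[
u^{\rm far}(x):=-\ve H(\ve x)F_0 .
\]
It varies on the scale $|x|\sim\gamma^{-1/2}$, where it has the same order of
magnitude as $u^0$. Seen from the body it is the uniform stream $-\ve MF_0$,
so it shifts the velocity that the Stokes problem sees at infinity. Let $u^1$
be the decaying Stokes flow with the constant boundary value $MF_0$. The term
$\ve u^1$ restores the boundary condition.

\begin{thm}\label{thm3}
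Under the assumptions of Theorem \ref{thm1},
\begin{gather}
\|v-U-u^0-\ve u^1-u^{\rm far}\|_\ul\le C\delta^2\log(e/\delta),\label{comp}\\
|F-F_0+\ve RMF_0|\le C\delta^2 .\label{force}
\end{gather}
\end{thm}

Formula \eqref{force} is the law of Harper and Chang. For symmetric bodies
the error is proportional to the slip velocity.

\begin{thm}\label{thm4}
Assume in addition that $\sB=-\sB$ and $h(-x)=-h(x)$. After decreasing
$\delta_0$, we have
\begin{equation}\label{forcesym}
|F-RV+\ve RMRV|\le C\delta|V| .
\end{equation}
In particular, for the unit sphere with $h=\omega\times x$ and $V=V_1e_1$,
\[
\big|F_2-c_S\gamma^{1/2}V_1\big|\le C(\gamma+|V_1|+|\omega|)\,|V_1| .
\]
\end{thm}

The relative error is $O(\gamma^{1/2}+(|V|+|\omega|)\gamma^{-1/2})$, which
tends to zero exactly in the regime of \eqref{saff}. In dimensional variables
the lift is $c_S\mu a^2V_1(\dot\gamma/\nu)^{1/2}$, where $a$ is the radius,
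$\dot\gamma$ is the shear rate, and $\mu$, $\nu$ are the dynamic and kinematic
viscosities. The value $6.46$ is Saffman's numerical evaluation of the
coefficient. None of our proofs uses it.

Finally, we let the sphere move freely under an external force parallel to
the flow.

\begin{thm}\label{thm5}
Let a homogeneous unit ball of mass $m_0$ be subject to the external force
$ge_1$. There is $\delta_1>0$, depending on $m_0$, with the following property.
If $\gamma>0$ and $\gamma+|g|\le\delta_1$, then the Navier--Stokes equations,
coupled to Newton's laws for the ball through the no-slip condition, have a
smooth solution for all $t\in\R$ whose velocity approaches $\gamma x_2e_1$ at
spatial infinity. The ball spins at a constant angular velocity, and its
center $z(t)$ crosses the streamlines with the constant velocity
\[
z_2'=-\frac{c_S}{36\pi^2}\,\gamma^{1/2}g+O\big((\gamma+|g|)|g|\big),
\]
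where the implicit constant depends on $m_0$.
\end{thm}

\begin{rem}\rm
Theorem \ref{thm1} includes the range $|V|\gtrsim\gamma^{1/2}$ of \cite{Mc}, but
there the error in \eqref{forcesym} is no smaller than the lift. We prove
uniqueness only in the ball in which the fixed point is found, and we do not
study stability.
\end{rem}

Section \ref{S3} moves the problem to the whole space and estimates the
kernel $G$. Section \ref{S4} proves Theorem \ref{thm1}. The layer is studied in
Section \ref{S5}. Theorems \ref{thm3} and \ref{thm4} are proved in
Section \ref{S6}, and Theorem \ref{thm5} in Section \ref{S7}.

\section{Reformulation and Preliminary}\label{S3}

From now on $0<\gamma\le1$ and $|V|\le1$.

\subsection{Reformulation}

Since $U\cdot\nabla U=\gamma V_2e_1$, we put $u=v-U$ and $p=\pi+\gamma V_2x_1$.
We look for $(u,p)$ in all of $\R^3$, together with a force $\sigma$ supported
on $\partial\sB$, such that
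\begin{equation}\label{whole}
\left\{
\begin{aligned}
&-\Delta u+U\cdot\nabla u+\gamma u_2e_1+\nabla p=\sigma+N(u,u),\quad \dv u=0
&&\text{in }\R^3,\\
&\tr u=b:=h-U&&\text{on }\partial\sB .
\end{aligned}\right.
\end{equation}
Here $\tr$ is the trace and $N(u,\tilde u)_j:=-\sum_l\partial_l(u_l\tilde u_j)$.
The field $v=U+u$ then solves the Navier--Stokes equations on both sides of
$\partial\sB$, and $-\sigma$ is the jump of $\mathbb T(v,\pi)n$. Because
$h\cdot n=0$, the interior stress has zero total force and torque. Hence
\begin{equation}\label{Fsigma}
F=-\int\sigma,\qquad L=-\int x\times\sigma .
\end{equation}

We use the following standard facts \cite[Chapters IV, V and IX]{Ga}. Let $Z$ be
the space of fields in $H^{1/2}(\partial\sB)$ with zero flux. For $\beta\in Z$,
the Stokes problems in $\sB$ and in $\Omega$ with boundary value $\beta$ have
unique solutions $(w,q)$ such that $w\in L^6$, $\nabla w,q\in L^2$ and
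$\int_\sB q=0$. These norms are bounded by $C\|\beta\|_Z$. Also, an
$H^1_{\rm loc}$ solution of the stationary Navier--Stokes equations with smooth
Dirichlet data is smooth up to the boundary.

Gluing the two Stokes solutions, we define $\Sigma\beta:=-\Delta w+\nabla q$.
This distribution is supported on $\partial\sB$. If $\cS$ denotes the Fourier
multiplier $P(k)/|k|^2$, then
\begin{equation}\label{Sigma}
\tr\cS\Sigma\beta=\beta,\qquad
\|\Sigma\beta\|_{H^{-1}(\R^3)}+\|\cS\Sigma\beta\|_\ul\lesssim\|\beta\|_Z .
\end{equation}
In this notation $u^0=\cS\Sigma b$, $F_0=-\int\Sigma b$, $u^1=\cS\Sigma(MF_0)$,
and $\int\Sigma\xi=R\xi$ for every constant vector $\xi$.

Now replace the right-hand side of the first equation in \eqref{whole} by a
given force $f$. Taking the Fourier transform and eliminating the pressure, we get
\begin{equation}\label{fourier}
\begin{gathered}
(|k|^2+iV\cdot k)\hat u-\gamma k_1\partial_{k_2}\hat u
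+\gamma\hat u_2\Big(e_1-\frac{2k_1k}{|k|^2}\Big)=P\hat f,\\
k\cdot\hat u=0,\qquad i|k|^2\hat p=k\cdot\hat f-2\gamma k_1\hat u_2 .
\end{gathered}
\end{equation}
Along the line $s\mapsto K(s)$ this is an ordinary differential equation.
Consider the solution of
\begin{equation}\label{kelvin}
a'(s)=\gamma a_2(s)\Big(e_1-\frac{2k_1K(s)}{|K(s)|^2}\Big),\qquad a(t)=P(K(t))\xi .
\end{equation}
It satisfies $(K\cdot a)'=0$, $(|K|^2a_2)'=0$ and
$(k_3a_1-k_1a_3)'=\gamma k_3a_2$. Thus $a(0)$ is the vector in \eqref{Gdef}.
Variation of constants leads to the operator $\cG_V$ given by
\begin{equation}\label{GV}
\widehat{\cG_Vf}(k):=\int_0^\infty e^{-i\varphi}G(t,k)\hat f(K(t))\,dt,\qquad
\varphi:=\int_0^tV\cdot K(s)\,ds .
\end{equation}
The matrix $G$ is even in $k$, while $K$ and $\varphi$ are odd. In particular
$\cG_V$ preserves real fields.

\subsection{Preliminary}

We introduce
\begin{gather*}
\rho=\rho(k):=|k|+\big(\gamma\min\{|k_1|,\ve\}\big)^{1/3},\qquad \tau:=t\rho(k)^2,\\
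A:=\rho^{-2}+\gamma\rho^{-4},\qquad B:=\frac1{\rho|k|},\qquad
W:=1+\frac{\gamma|k_3|}{\rho^3}.
\end{gather*}
The function $\rho$ is even and subadditive, and $|k|\le\rho\le|k|+\ve$. It
satisfies $\gamma|k_1|\le\rho^3$, and
\begin{equation}\label{dich}
\text{either }\ |k|\ge\rho/2\quad\text{or}\quad\gamma|k_1|\ge\rho^3/8 .
\end{equation}
It follows that
\begin{equation}\label{elem}
B\lesssim A,\qquad |k_1|\rho A\le2,\qquad |k_3|\rho A\le W,\qquad
|k_1|W\le2\kappa,\qquad W\le\rho^2A .
\end{equation}
We write $A(\lambda):=\lambda^{-2}+\gamma\lambda^{-4}$ for $\lambda>0$.

\begin{lem}\label{lem:shell}
For $\lambda>0$, let $D_\lambda:=\{\rho\le\lambda\}$. Then
\begin{gather}
|D_\lambda|\lesssim\frac\lambda{A(\lambda)},\qquad
\int_{D_\lambda}A\,dk\lesssim\lambda,\qquad
\int_{D_\lambda}B\,dk\lesssim\frac1{\lambda A(\lambda)},\label{shell1}\\
\int_{D_{2\lambda}\setminus D_\lambda}\min\Big\{A,\frac1{\rho|k_3|}\Big\}^2dk
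\lesssim\frac1\lambda,\qquad
\int_\R A\,dk_1\lesssim\frac1{|k_\perp|}.\label{shell2}
\end{gather}
\end{lem}

\begin{proof}
On $D_\lambda$ we have $|k_\perp|\le\lambda$ and $|k_1|\lesssim1/(\lambda A(\lambda))$.
This gives the bound on $|D_\lambda|$. The other bounds in \eqref{shell1} follow
by summing over dyadic shells and using $B\le1/(\rho|k_\perp|)$. In the first
integral of \eqref{shell2}, integration in $k_3$ gives $CA(\lambda)/\lambda$,
while $(k_1,k_2)$ ranges over a set of area at most $C/A(\lambda)$. For the last
integral, use
$A\le2|k|^{-2}+C\gamma\big((\gamma|k_1|)^{1/3}+|k_\perp|\big)^{-4}$.
\end{proof}

Direct computation gives $E\ge t(|k|^2+|K|^2)/6$ and $E\ge\gamma^2k_1^2t^3/12$.
Therefore $e^{-E}\lesssim e^{-c\tau}$. From $|K-k|=\gamma|k_1|t$ we also obtain
\begin{equation}\label{Kk}
|K-k|\le\tau\min\Big\{\rho,\frac\gamma\rho\Big\},\qquad
\frac\rho{1+\tau}\le\rho(K)\le\rho(1+\tau),\qquad
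|\varphi|\le\frac{|V|(1+\tau)^2}\rho .
\end{equation}
For the lower bound on $\rho(K)$ we used $\rho\le\rho(K)+t\rho(K)^3$.

\begin{lem}\label{lem:G}
The kernel $G$ has the following properties.
\begin{enumerate}
\item[(i)] $|G|\lesssim(1+\gamma t)^2e^{-E}$.
\item[(ii)] If $|\xi_1|\le W(K)$ and $|\xi_2|,|\xi_3|\le1$, then
$|G\xi|\lesssim e^{-c\tau}\rho^2A$ and $|(G\xi)_2|\lesssim e^{-c\tau}\rho^2B$.
\item[(iii)] If $|k|\ge\ve$, then $|G-G_0|\lesssim\gamma t\,e^{-c\tau}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal I:=\int_0^t|K(s)|^{-2}ds$. By \eqref{Gdef},
\begin{equation}\label{abound}
|a_2|=\frac{|m|}{|k|^2},\qquad
|a|\lesssim|\xi|+\frac{|m|}{\kappa|k|}+\gamma|m|\,\mathcal I .
\end{equation}
Integration over the whole line gives $\kappa\mathcal I\le\pi/(\gamma|k_1|)$.
If $\gamma|k_1|t\le|k|/2$, then $|K(s)|\ge|k|/2$ on $[0,t]$. Combining the two
observations, we have
\begin{equation}\label{Ibound}
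\kappa\mathcal I\lesssim\min\Big\{\frac t{|k|},\frac1{\gamma|k_1|}\Big\}.
\end{equation}
Since $|m|\lesssim\kappa|K||\xi|$ and $|K|\le(1+\gamma t)|k|$, (i) follows.

Under the hypothesis of (ii), \eqref{elem} at the point $K$ gives
$|k_1\xi_1|\le2\kappa$. Hence $|m|\lesssim\kappa\rho(1+\tau)$, and so
$|a_2|\lesssim(1+\tau)\rho^2B$. We bound the three terms in \eqref{abound} as
follows. First, $|\xi|\lesssim1+\gamma\rho(K)^{-2}\lesssim(1+\tau)^2\rho^2A$.
Second, $|m|/(\kappa|k|)\lesssim(1+\tau)\rho^2B\lesssim(1+\tau)\rho^2A$.
Third, in either case of \eqref{dich}, the bound \eqref{Ibound} gives
$\gamma\rho\kappa\mathcal I\lesssim(1+\tau)\gamma\rho^{-2}$. The powers of
$1+\tau$ are absorbed by $e^{-E}$, and (ii) follows.

If $|k|\ge\ve$, then $\gamma t\le t|k|^2\le\tau\le4t|k|^2$. We have
$|E-t|k|^2|\le\gamma t\,\tau(1+\tau)$ and $|P(K)-P(k)|\lesssim\gamma t$.
The proof of (i), applied at $K(s)$, gives $|a(s)|\lesssim(1+\tau)^2|\xi|$ on
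$[0,t]$. So \eqref{kelvin} yields $|a(0)-a(t)|\lesssim\gamma t(1+\tau)^2|\xi|$.
This proves (iii).
\end{proof}

Put $\Xi(k):=\int_0^\infty|G-G_0|\,dt$. By Lemma \ref{lem:G}, for every fixed $j$,
\begin{equation}\label{GA}
\int_0^\infty(1+\tau)^j|G|\,dt\lesssim A,\qquad
\Xi\lesssim
\begin{cases}A+|k|^{-2},&|k|\le\ve,\\ \gamma|k|^{-4},&|k|\ge\ve .\end{cases}
\end{equation}
Together with \eqref{shell1} this gives
\begin{equation}\label{Xi}
\int_{\R^3}\Xi\lesssim\ve,\qquad
\int_{\R^3}\min\{|k|^2,1\}\,\Xi\lesssim\gamma,\qquad
\int_{|k|\le1}|k|\,\Xi\lesssim\gamma\log\frac e\gamma .
\end{equation}
Thus \eqref{Hdef} converges absolutely. Since $G-G_0$ depends only on
$(\gamma t,k/\ve)$,
\begin{equation}\label{scale}
\frac1{(2\pi)^3}\int_{\R^3}\int_0^\infty(G-G_0)e^{ik\cdot x}\,dt\,dk=\ve H(\ve x).
\end{equation}

High frequencies will be estimated through
\[
Jg(k):=\int_0^\infty(1+\tau)^4e^{-E/2}|g(K(t))|\,dt .
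\]

\begin{lem}\label{lem:J}
For $1\le r\le2$,
\[
\big\||k|^rJg\big\|_{L^2(|k|\ge1)}\lesssim
\|g/W\|_{L^\infty(|k|\le1)}+\big\||k|^{r-2}g\big\|_{L^2(|k|\ge1)} .
\]
\end{lem}

\begin{proof}
Let $|k|\ge1$. Any fixed power of $1+\tau$, multiplied by $e^{-E/2}$, is at most
$Ce^{-ct(|k|^2+|K|^2)}$.

Suppose first that $g$ vanishes in the unit ball, and put $g_r=|k|^{r-2}|g|$.
Since $|k|\lesssim(1+\tau)|K|$, the Cauchy--Schwarz inequality gives
\[
(|k|^rJg)^2\lesssim
\Big(\int_0^\infty|k||K|e^{-ct(|k|^2+|K|^2)}g_r(K)\,dt\Big)^2
\lesssim\int_0^\infty|K|^2e^{-ct|K|^2}g_r(K)^2\,dt .
\]
For each $t$ the map $k\mapsto K$ preserves measure. Integrating in $k$ and
then in $t$, we obtain $C\|g_r\|_{L^2}^2$.

Suppose next that $g$ is supported in the unit ball and $|g|\le W$. Then
$|g(K)|\lesssim(1+\tau)^2$, so $Jg\lesssim1$. If $|k|\ge2$, the condition
$|K(t)|\le1$ forces $t\ge1/2$, and hence $Jg\lesssim e^{-c|k|^2}$.
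\end{proof}

\section{Solvability}\label{S4}

Let $\varpi_0:=1+\rho$ and $\varpi_1:=\rho$. For $s\in\{0,1\}$, let $X_s$ be
the Banach space of real solenoidal fields, and $Y_s$ that of real fields,
whose Fourier transforms are functions with finite norms
\begin{align*}
\|u\|_{X_s}&:=\esssup\frac1{\varpi_s}\Big(\frac{|\hat u|}A+\frac{|\hat u_2|}B\Big)
+\big\||k|\hat u\big\|_{L^2(|k|\ge1)},\\
\|f\|_{Y_s}&:=\esssup\frac1{\varpi_s}\Big(\frac{|\hat f_1|}W+|\hat f_2|+|\hat f_3|\Big)
+\big\||k|^{-1}\hat f\big\|_{L^2(|k|\ge1)} .
\end{align*}
The index $s=1$ is needed only for Theorem \ref{thm4}. By \eqref{shell1},
\begin{equation}\label{embed}
\|\widehat{u^\flat}\|_{L^1}+\|\widehat{u^\sharp}\|_{L^\infty}+\|u^\sharp\|_{H^1}
+\|u\|_\ul\lesssim\|u\|_{X_0}\le\|u\|_{X_1}.
\end{equation}
If $\sigma\in H^{-1}$ is supported in $\overline{\mathbb B_1}$, then
$|\hat\sigma|+|\nabla\hat\sigma|\lesssim(1+|k|)\|\sigma\|_{H^{-1}}$. Hence
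\begin{equation}\label{sigmaY}
\|\sigma\|_{Y_0}\lesssim\|\sigma\|_{H^{-1}},\qquad\text{and}\qquad
\|\sigma\|_{Y_1}\lesssim\|\sigma\|_{H^{-1}}\quad\text{if }\int\sigma=0 .
\end{equation}

We begin with the linear problem.

\begin{lem}\label{lem:lin}
For $s\in\{0,1\}$,
\[
\|\cG_Vf\|_{X_s}\lesssim\|f\|_{Y_s},\qquad
\|(\cG_V-\cG_0)f\|_{X_0}\lesssim|V|\,\|f\|_{Y_1}.
\]
For $f\in Y_0$, the field $u=\cG_Vf$ solves
$-\Delta u+U\cdot\nabla u+\gamma u_2e_1+\nabla p=f$ in the sense of distributions,
with $p\in C_0+L^2$.
\end{lem}

\begin{proof}
By \eqref{Kk}, $\varpi_s(K)\le(1+\tau)\varpi_s(k)$. The pointwise bounds on
$\hat u$ and $\hat u_2$ therefore follow from Lemma \ref{lem:G}(ii) and
$\int_0^\infty e^{-c\tau}\rho^2dt=1/c$. For $|k|\ge1$, Lemma \ref{lem:G}(i)
gives $|\hat u|\lesssim J\hat f$, and we apply Lemma \ref{lem:J} with $r=1$.
For $\cG_V-\cG_0$ the same argument applies with the additional factor
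$|e^{-i\varphi}-1|\le|V|(1+\tau)^2/\rho$, and $\varpi_1/\rho\le\varpi_0$.

On almost every line parallel to $e_2$, the function \eqref{GV} is locally
absolutely continuous and solves \eqref{fourier}. Both $\hat u$ and $\hat f$
are locally integrable, so \eqref{fourier} holds in distributions. By
\eqref{elem} and $\gamma|k_1|\le\rho^3$, we have
$|\hat p|\lesssim|k|^{-7/3}\|f\|_{Y_0}$ for $|k|\le1$. Also $\hat p\in L^2(|k|\ge1)$.
\end{proof}

The next lemma is the key estimate. The lift-up effect forces the large
majorant $A$, which alone would not be reproduced by the nonlinearity. The
estimate closes because $\hat u_2$ obeys the better bound $B$ and because
$\hat f_1$ is allowed the weight $W$.

\begin{lem}\label{lem:bil}
For $s\in\{0,1\}$, we have
$\|N(u,\tilde u)\|_{Y_s}\lesssim\|u\|_{X_s}\|\tilde u\|_{X_s}$.
\end{lem}

\begin{proof}
Let both norms be one. By \eqref{embed}, each of $u^\sharp\otimes\tilde u^\sharp$,
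$u^\flat\otimes\tilde u^\sharp$ and $u^\sharp\otimes\tilde u^\flat$ has a
Fourier transform bounded in $L^2\cap L^\infty$. Since $|k|\le\varpi_s$, their
divergences are bounded in $Y_s$. We may thus assume that $u=u^\flat$ and
$\tilde u=\tilde u^\flat$. Then only $|k|\le2$ occurs, and only the pointwise
part of the norm has to be estimated. Using $k\cdot\hat u=0$ and \eqref{elem},
we have
\begin{equation}\label{u3}
|\hat u|\lesssim\rho^sA,\qquad|\hat u_2|\lesssim\rho^sB,\qquad
|k_3\hat u_3|\lesssim\rho^{s-1},
\end{equation}
and the same for $\tilde u$. Put $Q_{lj}:=|\hat u_l|*|\hat{\tilde u}_j|$.
We claim that
\begin{equation}\label{Q}
Q_{lj}\lesssim\rho^{1+s}A\ \text{ for all }l,j,\qquad
|k_\perp|(Q_{2j}+Q_{j2})\lesssim\rho^s\ \text{ for all }j,\qquad
|k_3|Q_{33}\lesssim\rho^s .
\end{equation}
This suffices. Indeed $|\hat N_j|\lesssim|k_1|Q_{1j}+|k_2|Q_{2j}+|k_3|Q_{3j}$.
By \eqref{elem} and \eqref{Q}, all nine terms are $O(\rho^s)$ except
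$|k_3|Q_{31}$. That term is $O(\rho^sW)$ and occurs only in $\hat N_1$.

To prove \eqref{Q}, write $k=k'+k''$, $\rho'=\rho(k')$ and $\rho''=\rho(k'')$.

{\it The region $\rho',\rho''\le3\rho$.} Here $(\rho'\rho'')^s\lesssim\rho^s$,
so it is enough to take $s=0$. All integrals in this step are over this
region. One of $\rho',\rho''$ is at least $\rho/2$, and \eqref{shell1} gives
$\int A(k')A(k'')\,dk'\lesssim\rho A(\rho)$.

Next consider $\int A(k')B(k'')\,dk'$. The part where $\rho''\le\rho/2$ is at
most $CA(\rho)\int_{D_\rho}B\lesssim1/\rho$. In the remaining part we integrate
first in $k_1'$ by \eqref{shell2}, and obtain the bound
\[
\frac C\rho\int_{|k_\perp'|\le3\rho}\frac{dk_\perp'}{|k_\perp'|\,|k_\perp-k_\perp'|}
\lesssim\frac1\rho\log\Big(2+\frac\rho{|k_\perp|}\Big)\lesssim\frac1{|k_\perp|}.
\]

For $Q_{33}$ we use $|k_3|\le|k_3'|+|k_3''|$ and the last bound in \eqref{u3}.
By symmetry it remains to bound $\int A(k')/\rho''\,dk'$. The part where
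$\rho''\ge\rho/2$ is at most $C\rho^{-1}\int_{D_{3\rho}}A\lesssim1$. The other
part is at most $CA(\rho)\int_{D_\rho}dk''/\rho''\lesssim1$, by \eqref{shell1}.

{\it The complementary region.} Here $\rho'$ and $\rho''$ are comparable to a
common dyadic number $\lambda$ with $\rho\lesssim\lambda\lesssim1$. By
\eqref{shell1}, the contribution of one such $\lambda$ to any $Q_{lj}$ is at most
$C\lambda^{1+2s}A(\lambda)$. If $l=2$ or $j=2$, it is at most $C\lambda^{2s-1}$.
The latter bound also holds for $l=j=3$, by \eqref{u3}, \eqref{shell2} and the
Cauchy--Schwarz inequality. Finally, for $s\in\{0,1\}$,
\[
\sum_\lambda\lambda^{1+2s}A(\lambda)\lesssim\rho^{1+s}A(\rho),\qquad
\sum_\lambda\lambda^{2s-1}\lesssim\rho^{s-1}.
\]
Since $|k_\perp|\le\rho$, the claim \eqref{Q} follows.
\end{proof}

To impose the boundary condition we compare $\cG_V$ with $\cS$ near the body.
Put $\eta:=\gamma+|V|$.

\begin{lem}\label{lem:near}
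Let $\sigma\in H^{-1}$ be supported in $\overline{\mathbb B_1}$, and let
$d:=(\cG_V-\cS)\sigma$. Then
\[
\|d^\sharp\|_{H^2}+\Big\|d-\ve M\int\sigma\Big\|_{H^1(\mathbb B_2)}
\lesssim\eta\|\sigma\|_{H^{-1}} .
\]
\end{lem}

\begin{proof}
Let $\|\sigma\|_{H^{-1}}=1$. We have
\[
\hat d(k)=\int_0^\infty(e^{-i\varphi}G-G_0)\hat\sigma(k)\,dt
+\int_0^\infty e^{-i\varphi}G\,\big(\hat\sigma(K)-\hat\sigma(k)\big)\,dt .
\]
Let $|k|\ge1$. By \eqref{Kk} and \eqref{GA}, the first integral is
$O(\eta|k|^{-3}|\hat\sigma(k)|)$. In the second we use
\[
|\hat\sigma(K(t))-\hat\sigma(k)|\le\gamma|k|\int_0^t|\widehat{x_2\sigma}(K(t'))|\,dt'
\]
and $E(t')\le E(t)$. This bounds it by $C\gamma|k|^{-1}J(\widehat{x_2\sigma})$.
Lemma \ref{lem:J} now gives $\|d^\sharp\|_{H^2}\lesssim\eta$.

For the low frequencies, write $d^\flat(x)=\int\Gamma(x,y)\sigma(y)\,dy$.
Averaging over $k$ and $-k$ gives
\[
\Gamma(x,y)=\frac1{(2\pi)^3}\int_{|k|\le1}\int_0^\infty
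\big(G\cos(\alpha-\vartheta)-G_0\cos\alpha\big)\,dt\,dk,
\]
where $\alpha:=k\cdot(x-y)$ and $\vartheta:=(K-k)\cdot y+\varphi$. For
$x,y\in\mathbb B_2$, \eqref{Kk} gives $|\alpha|\le4|k|$ and
$|\vartheta|\lesssim\eta(1+\tau)^2/\rho$. The integrand minus $G-G_0$ equals
\[
(G-G_0)(\cos\alpha-1)+G\big(\cos(\alpha-\vartheta)-\cos\alpha\big).
\]
Since $|\cos(\alpha-\vartheta)-\cos\alpha|\lesssim|\alpha||\vartheta|+\min\{\vartheta^2,1\}$,
this is bounded by a constant times
\begin{equation}\label{maj}
|k|^2|G-G_0|+(1+\tau)^4|G|\big(\eta+\min\{\eta^2\rho^{-2},1\}\big).
\end{equation}
The same bound holds for its derivatives $\nabla_x$, $\nabla_y$ and
$\nabla_x\nabla_y$. Indeed, these are bounded by a constant times
\[
|k|^2|G-G_0|+|G|\big(|k||\vartheta|+|K-k|(|k|+|\vartheta|)\big),
\]
and \eqref{Kk} applies.

By \eqref{GA} and \eqref{shell1}, the second term of \eqref{maj} has integral at
most $C\sum_\lambda\lambda(\eta+\min\{\eta^2\lambda^{-2},1\})\lesssim\eta$, the
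sum being over dyadic $\lambda\le2$. By \eqref{Xi}, the first term has integral
$O(\gamma)$, and so does the part $|k|>1$ of \eqref{scale}. Hence
$\Gamma-\ve M$ and the three derivatives above are $O(\eta)$ on
$\mathbb B_2\times\mathbb B_2$. Pairing with $\sigma$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The operator $\tr\cG_V\Sigma$ maps $Z$ into $Z$, because $\cG_V$ produces
solenoidal fields in $\R^3$. By \eqref{Sigma} and Lemma \ref{lem:near},
\begin{equation}\label{trace}
\Big\|\tr\cG_V\Sigma\beta-\beta-\ve M\int\Sigma\beta\Big\|_Z\lesssim\eta\|\beta\|_Z .
\end{equation}
For small $\delta_0$ it therefore has an inverse $\Lambda$ of norm at most two.
Note that $b\in Z$ and $\|b\|_Z\lesssim\delta$. For $u\in X_0$, define
\[
\beta(u):=\Lambda\big(b-\tr\cG_VN(u,u)\big),\qquad
\Phi(u):=\cG_V\big(\Sigma\beta(u)+N(u,u)\big).
\]
Then $\tr\Phi(u)=b$. By \eqref{sigmaY} and Lemmas \ref{lem:lin} and \ref{lem:bil},
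with all norms in $X_0$,
\[
\|\Phi(u)\|\lesssim\delta+\|u\|^2,\qquad
\|\Phi(u)-\Phi(\tilde u)\|\lesssim(\|u\|+\|\tilde u\|)\|u-\tilde u\| .
\]
So there is $r_0>0$, depending only on $\sB$, such that $\Phi$ is a contraction
of the ball $\{\|u\|_{X_0}\le r_0\}$ when $\delta_0$ is small. Its fixed point
solves \eqref{whole} with $\sigma=\Sigma\beta$ and $\beta=\beta(u)$, and
\begin{equation}\label{size}
\|u\|_{X_0}+\|\beta\|_Z\lesssim\delta,\qquad\|N(u,u)\|_{Y_0}\lesssim\delta^2 .
\end{equation}

The pair $(v,\pi)$ is smooth up to $\partial\sB$ from both sides. Thus $\sigma$
is a smooth surface density, so that $\sigma\in H^{-3/4}$ and $\cS\sigma\in C_0$.
Since $u^\sharp\in H^1$, we have $N(u,u)^\sharp\in H^{-1/2}$. Lemma \ref{lem:J}
with $r=5/4$ gives $u^\sharp\in H^{5/4}$. Then $N(u,u)^\sharp\in L^2$, and
Lemma \ref{lem:J} with $r=2$ gives $(\cG_VN(u,u))^\sharp\in H^2$. In the
decomposition
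\begin{equation}\label{decomp}
u=\cS\sigma+(\cG_V-\cS)\sigma+\cG_VN(u,u),
\end{equation}
the last two terms therefore have integrable Fourier transforms; for the middle
one we use Lemma \ref{lem:near}. Hence $u\in C_0$.
\end{proof}

\section{Far-field Layer}\label{S5}

By \eqref{scale}, the field $\ve H(\ve x)\xi$ is the difference between the
responses of the shear flow and of the Stokes system to a point force $\xi$.
We first determine the sign of its lateral component at the origin.

\begin{proof}[Proof of Proposition \ref{pro2}]
Absolute convergence was shown in \eqref{Xi}, and it implies $H\in C_0$.
Let $\gamma=1$. By \eqref{Gdef}, $G_{21}=-e^{-E}k_1(k_2+tk_1)/|k|^2$. For each
$t>0$, both $G_{21}$ and $(G_0)_{21}$ are integrable in $k$, and the latter is
odd in $k_2$. Fubini's theorem gives the formula in \eqref{cS}.

Fix $t$, and put $\ell:=tk_1/2$ and $\mu:=k_2+\ell$. Then
$E=t(\kappa^2+\mu^2+\ell^2/3)$ is even in $\mu$, and
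\[
\frac{k_1(k_2+tk_1)}{|k|^2}=\frac{k_1(\mu+\ell)}{\kappa^2+(\mu-\ell)^2}.
\]
The values of this quotient at $\mu$ and $-\mu$ add up to
\[
\frac{tk_1^2\,(\kappa^2+\ell^2+3\mu^2)}
{(\kappa^2+(\mu-\ell)^2)(\kappa^2+(\mu+\ell)^2)},
\]
which is positive for $k_1\ne0$. So the inner integral in \eqref{cS} is positive
for every $t>0$.
\end{proof}

We next show that the layer describes $\cG_V-\cS$ in the whole space.

\begin{lem}\label{lem:far}
Let $\sigma$ and $d$ be as in Lemma \ref{lem:near}, and let $\eta\le1$. Then
$\|\ve H(\ve\,\cdot)\|_\ul\lesssim\ve$ and
\[
\Big\|d-\ve H(\ve\,\cdot)\int\sigma\Big\|_\ul
\lesssim\eta\log(e/\eta)\,\|\sigma\|_{H^{-1}} .
\]
\end{lem}

\begin{proof}
By \eqref{GA}, $\||k|\Xi\|_{L^2(|k|\ge1)}\lesssim\gamma$. Together with
\eqref{Xi}, this proves the first bound. Together with Lemma \ref{lem:near}, it
disposes of the high frequencies in the second.

Let $\|\sigma\|_{H^{-1}}=1$ and $|k|\le1$. The Fourier transform of the
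difference is
\[
\int_0^\infty(G-G_0)\big(\hat\sigma(k)-\hat\sigma(0)\big)\,dt
+\int_0^\infty G\big(e^{-i\varphi}\hat\sigma(K)-\hat\sigma(k)\big)\,dt .
\]
By \eqref{Kk} and \eqref{GA}, it is bounded by
$C\big(|k|\Xi+A\min\{\eta/\rho,1\}\big)$. By \eqref{Xi} and \eqref{shell1}, the
integral of this function over $|k|\le1$ is $O(\eta\log(e/\eta))$.
\end{proof}

\section{Small Reynolds Number Limit}\label{S6}

\begin{proof}[Proof of Theorem \ref{thm3}]
We have $b=\tr\cG_V\Sigma\beta+\tr\cG_VN(u,u)$ and $\int\Sigma\beta=-F$.
Hence \eqref{trace} and \eqref{size} give
\[
\beta=b+\ve MF+O(\delta^2)\quad\text{in }Z .
\]
Applying $-\int\Sigma$, we find $F=F_0-\ve RMF+O(\delta^2)$. In particular
$F-F_0=O(\ve\delta+\delta^2)$. Since $\ve^2\le\delta$, we may replace $F$ by
$F_0$ in the terms of order $\ve$. This proves \eqref{force}, and also
\begin{equation}\label{beta}
\beta=b+\ve MF_0+O(\delta^2)\quad\text{in }Z .
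\end{equation}

We now estimate the three terms of \eqref{decomp} in the norm $\|\cdot\|_\ul$.
The first is $u^0+\ve u^1+O(\delta^2)$, by \eqref{beta} and \eqref{Sigma}. The
second is $u^{\rm far}+O(\delta^2\log(e/\delta))$, by Lemma \ref{lem:far} and
the bound on $F-F_0$. The third is $O(\delta^2)$, by \eqref{size}. This proves
\eqref{comp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $u^*$ and $\beta^*$ correspond to the same $\gamma$ and $h$, but to $V=0$.
In that case $b$ is odd in $x$, and $\cG_0$, $\Sigma$, $\Lambda$ and $N$ preserve
odd fields. An odd force has zero integral. By \eqref{sigmaY} and
Lemmas \ref{lem:lin} and \ref{lem:bil} with $s=1$, the contraction argument
therefore works in the odd subspace of $X_1$. By uniqueness in $X_0$, its fixed
point is $u^*$. Thus
\[
f^*:=\Sigma\beta^*+N(u^*,u^*)\quad\text{satisfies}\quad
\|f^*\|_{Y_1}\lesssim\delta,\qquad\text{and}\qquad\int\Sigma\beta^*=0 .
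\]

Put $\bar u:=u-u^*$ and $\bar\beta:=\beta-\beta^*$. Then $\tr\bar u=-V$ and
\[
\bar u=\cG_V\Sigma\bar\beta+\zeta,\qquad
\zeta:=\cG_V\big(N(u,u)-N(u^*,u^*)\big)+(\cG_V-\cG_0)f^* .
\]
Lemmas \ref{lem:lin} and \ref{lem:bil} give
$\|\zeta\|_{X_0}\lesssim\delta(\|\bar u\|_{X_0}+|V|)$. Since
$\bar\beta=-\Lambda(V+\tr\zeta)$, we also have
$\|\bar u\|_{X_0}+\|\bar\beta\|_Z\lesssim|V|+\|\zeta\|_{X_0}$. For small $\delta_0$
it follows that
\[
\|\bar u\|_{X_0}+\|\bar\beta\|_Z\lesssim|V|,\qquad\|\zeta\|_{X_0}\lesssim\delta|V| .
\]
Now $F=-\int\Sigma\bar\beta$, so $|F|\lesssim|V|$, and \eqref{trace} gives
$\bar\beta=-V+\ve MF+O(\delta|V|)$. Applying $-\int\Sigma$, we obtain
\[
F=RV-\ve RMF+O(\delta|V|).
\]
Substituting this relation into itself and using $\ve^2\le\delta$ proves
\eqref{forcesym}. For the sphere, $R=6\pi I$ and $c_S=-36\pi^2M_{21}$.
\end{proof}

\section{Lateral Migration}\label{S7}

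\begin{proof}[Proof of Theorem \ref{thm5}]
In this proof the constants may depend on $m_0$.

{\it Reduction to a finite-dimensional problem.}
Given small $V$ and $\omega$, let $(v,\pi)$ be the solution for the unit sphere
with $h=\omega\times x$. Define $z(t)$ by $z(0)=0$ and $z'=\gamma z_2e_1-V$, so
that $z''=-\gamma V_2e_1$. Outside the ball centered at $z(t)$, the velocity
$z'(t)+v(x-z(t))$ and the pressure $p(x-z(t))$ solve the time-dependent
Navier--Stokes equations. This velocity equals that of the rigid body on its
boundary, and it differs from $\gamma x_2e_1$ by $u(x-z(t))$.

The fluid exerts the force $F-\frac{4\pi}3\gamma V_2e_1$ and the torque $L$ on
the ball. Newton's laws therefore reduce to
\begin{equation}\label{newton}
\mathcal F:=F+ge_1+\Big(m_0-\frac{4\pi}3\Big)\gamma V_2e_1=0,\qquad L=0 .
\end{equation}

{\it Continuity of $(F,L)$ in $(V,\omega)$.}
Let $(V^j,\omega^j)\to(V,\omega)$. Write the solutions as $u^j=\cG_{V^j}f^j$,
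where $f^j=\Sigma\beta^j+N(u^j,u^j)$. Along a subsequence, $\beta^j$ converges
weakly in $Z$ to some $\beta$, and $u^j$ converges weakly in $H^1_{\rm loc}$ to
some $u$ with $\|u\|_{X_0}\le r_0$. By Rellich's theorem, $f^j$ converges to
$f:=\Sigma\beta+N(u,u)$ in tempered distributions. Since $f^j$ is bounded in
$Y_0$, the functions $\hat f^j/(W\varpi_0)$ converge weakly-$*$ in $L^\infty$.

Test \eqref{GV} against a smooth function with compact support in
$\{k_1\ne0\}$, and change variables from $k$ to $K$. The result is the pairing of
$\hat f^j$ with a function that converges in $L^1(W\varpi_0\,dk)$, by dominated
convergence. Hence $u=\cG_Vf$. The boundary condition also passes to the limit,
so $\beta=\beta(u)$ and $u=\Phi(u)$. By uniqueness of the fixed point and
\eqref{Fsigma}, the force and the torque converge to those for $(V,\omega)$.

{\it Solution of \eqref{newton}.}
Put $\delta':=\gamma+|g|$, and let $|V|+|\omega|\le\delta'$. By \eqref{beta} and
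\eqref{faxen},
\[
\Big(V-\frac{\mathcal F}{6\pi},\ \omega+\frac L{8\pi}\Big)
=\Big(-\frac g{6\pi}e_1,\ -\frac\gamma2e_3\Big)+O(\delta'^{\,3/2}).
\]
For small $\delta_1$, the left-hand side is thus a continuous map of
$\{|V|+|\omega|\le\delta'\}$ into itself. Brouwer's theorem yields a solution of
\eqref{newton}. By \eqref{forcesym}, it satisfies
\[
6\pi(I-6\pi\ve M)V=-ge_1+O(\delta'|V|).
\]
Therefore $|V|\lesssim|g|$ and $z_2'=-V_2=\ve M_{21}g+O(\delta'|g|)$. Since
$M_{21}=-c_S/(36\pi^2)$, the proof is complete.
\end{proof}

\end{document}
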